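\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\M}{\mathcal M}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\cH}{\mathcal H}
\newcommand{\cW}{\mathcal W}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\fS}{\mathfrak S}
\newcommand{\tI}{\tilde I}
\newcommand{\git}{/\!\!/}
\newcommand{\pr}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\CT}{CT}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Hilb}{Hilb}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\tr}{tr}

\title{Vertex functions for singular Coulomb branches and their mirror symmetry}
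\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Three dimensional mirror symmetry predicts that $K$-theoretic curve counts in the Higgs and Coulomb branches of a gauge theory agree. For a general quiver, the Coulomb branch has no symplectic resolution and quasimap theory does not apply to it. We define a vertex function for the Coulomb branch of any quiver without loops. It counts holomorphic discs with boundary near a torus orbit in the smooth locus, and its coefficients are characters of half-forms on the singular spaces of such discs. We prove that it equals the quasimap vertex function of the Nakajima quiver variety, paired with the Lagrangian zero section. The parameters $q$ and $\hbar$ are independent, fixed points need not be isolated, and quivers of type $E_8$ and of wild type are included.

The proof describes the spaces of discs by complete intersections in products of Haiman's isospectral Hilbert schemes. In the cohomological limit, it identifies equivariant multiplicities of spaces of discs with contour integrals of the master function of the Higgs branch.
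\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Motivation from 3d mirror symmetry}

A three dimensional $\mathcal N=4$ gauge theory has a Higgs branch and a Coulomb branch. Okounkov predicted that $K$-theoretic counts of curves in the two branches, called \emph{vertex functions}, agree once K\"ahler and equivariant parameters are exchanged, see \cite{AO}. This was proved for hypertoric varieties by Smirnov and Zhou \cite{SZ}, for cotangent bundles of complete flag varieties by Dinkins \cite{Din}, and for all finite type $A$ bow varieties by Botta and Dinkins \cite{BD}.

In these examples both branches are resolved by GIT quotients with isolated torus fixed points. As the introduction of \cite{BD} points out, the first obstacle in general is that the Coulomb side has no definition. Usually there is not even a smooth variety in which to count curves. For example, the mirror of a Kleinian surface of type $D$ or $E$ is the closure of a minimal nilpotent orbit, which has no symplectic resolution.

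In this paper we define a curve count in the Coulomb branch of an arbitrary quiver without loops, and we prove its mirror symmetry. The torus fixed points of a Coulomb branch are typically singular, so we do not base our curves there. We ask instead that the boundary of a disc wind around the torus orbit of a distinguished smooth point. The interior of the disc may still pass through the singularities.

\subsection{Quiver varieties and Coulomb branches}\label{sec: setup}

Fix a quiver with vertices $I\sqcup\{\infty\}$, arrows $E$, and no oriented cycles. Any framed quiver without loops can be put in this form, by joining the vertex $i$ to $\infty$ by $w_i$ arrows and choosing an orientation. Fix vector spaces $V_i$ of dimension $v_i\ge1$, with $V_\infty=\C$, and set
\[
G=\prod_{i\in I}GL(V_i),\qquad N=\bigoplus_{e:i\to j}\Hom(V_i,V_j),\qquad A=(\C^\times)^E .
\]
The flavor torus $A$ has coordinates $a_e$ and scales the summands of $N$.

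We regard $\zeta\in\Z^I$ as the character $\prod_i(\det V_i)^{\zeta_i}$. It is \emph{generic} if $\sum_i\zeta_iv_i'\ne0$ for all dimension vectors $0\ne v'\le v$. In that case the Nakajima variety $X$ with stability $\zeta$ is smooth. It contains the smooth projective variety $Y=N\git_\zeta G$ as a Lagrangian. We write $L_\zeta$ for the ample line bundle on $Y$, and $V^X(z)$ for the vertex function of $X$. If $(v,1)$ is a Schur root, for instance if it lies in Kac's fundamental region, then $Y$ is nonempty for $\zeta$ in some chamber \cite{Kac,King}.

On the other side, let $\M$ be the Coulomb branch of $(G\times A,N)$, as defined by Braverman, Finkelberg and Nakajima \cite{BFN}. Its Hamiltonian reductions by the dual torus of $A$ are the Coulomb branch of $(G,N)$ and its partial resolutions. Thus maps to $\M$ play the role of quasimaps.

The variety $\M$ has a distinguished smooth point, the origin of its Whittaker section. A pair $m=(\zeta,d)\in\Z^I\times\Z^E$ is a cocharacter of a torus acting on $\M$, and applying it to this point gives a loop $\gamma_m$. Let $\Disc_m$ be the space of limits of holomorphic discs in the smooth locus of $\M$ with boundary near $\gamma_m$.

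\subsection{Main theorem}

The space $\Disc_m$ has two circle symmetries. One comes from rotating the disc and has weight $q$. The other scales the symplectic form and has weight $t$. We let $V^!_m$ be the character of half-forms on $\Disc_m$, divided by the same character for the constant loop. Definition \ref{def: vertex} makes this precise. The \emph{vertex function of the Coulomb branch} is
\[
V^!_\zeta(z^!)=\sum_{d\in\Z^E}V^!_{(\zeta,d)}\,(z^!)^d .
\]
Let $\Phi(u)=\prod_{j\ge0}(1-q^ju)$, extended multiplicatively to $K$-theory classes, and put
\[
\Gamma=\frac{\Phi(t\,\Omega_Y)}{\Phi(q\,\Omega_Y)},\qquad
\Gamma^!=\prod_{i\in I}\prod_{l=1}^{v_i}\frac{\Phi(qt^{l-1})}{\Phi(t^l)} .
\]

\begin{theorem}[Theorem \ref{thm: mirsym}]\label{thm: main}
For every generic $\zeta$,
\[
\chi\bigl(Y,\,L_\zeta\otimes\Gamma\otimes V^X(z)|_Y\bigr)=\Gamma^!\;V^!_\zeta(z^!)
\]
under the identification of parameters
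\[
t=q\hbar,\qquad z_i=q^{\zeta_i},\qquad z^!_e=-\hbar^{1/2}a_e .
\]
\end{theorem}

This has the shape of the main theorem of \cite{BD}. The parameter $\hbar^!$ there is $t^{-1}$, the factors $\Gamma$ and $\Gamma^!$ correspond to the factors $\Phi^\pm$, and the pair $(Y,L_\zeta)$ takes the place of the elliptic stable envelope.

The K\"ahler parameters $z$ are specialized because $\gamma_m$ is fixed only when rotation of the disc is combined with the cocharacter $m$. No information about the pairing is lost in this way. As $\zeta$ runs over a chamber, the disc counts determine the left side for all $z$ (Corollary \ref{cor: generic z}).

Botta and Dinkins ask how mirror symmetry degenerates to cohomology, where vertex functions should become contour integrals. Corollary \ref{cor: cohomology} carries out this degeneration for Theorem \ref{thm: main}.

\subsection{Strategy of the proof}

A disc in $\M$ determines a spectral curve in the plane for each factor of $G\times A$, together with a function on that curve. The zeros of these functions form a point in a product of Hilbert schemes. This gives a finite dimensional model.

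\begin{theorem}[Theorem \ref{thm: model}]\label{thm: intro model}
If $\Disc_m$ is nonempty, it is the product of a Banach space and a germ of an explicit irreducible subvariety $D_m$ of a product of Hilbert schemes of points in $\C^2$.
\end{theorem}

The variety $D_m$ is singular in general, and we use no obstruction theory on it. We define the sheaf of half-forms $\hat\cO$ by extending a line bundle from an open subset. The main geometric result is that this extension is well behaved.

\begin{theorem}[Theorem \ref{thm: half-forms}]\label{thm: intro half-forms}
The sheaf $\hat\cO$ is Cohen--Macaulay of rank one, and $\mathcal Hom(\hat\cO,\omega_{D_m})\cong\hat\cO$ near the base point.
\end{theorem}

To prove it, we realize $\hat\cO$ as a direct summand of the structure sheaf of a reducible Gorenstein scheme. Haiman's $n!$ theorem \cite{Hai} then identifies $V^!_m$ with a coefficient in an expansion in Macdonald polynomials. On the Higgs side, we prove a constant term formula for the left side of Theorem \ref{thm: main} that does not require isolated fixed points. Macdonald's orthogonality matches the two answers.

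\subsection{Connection with earlier work}

Bullimore, Dimofte, Gaiotto and Hilburn \cite{BDGH} argued that Neumann boundary conditions, supported on $Y$ in the Higgs branch, give Whittaker modules on the Coulomb branch. The corresponding Lagrangian section is central in Teleman's construction \cite{Tel21}. Our choice of boundary loops comes from these works.

Theorem \ref{thm: intro model} is an explicit analytic version of the finite dimensional models of arc spaces of Grinberg--Kazhdan and Drinfeld \cite{GK,Dr}. Such models were used to attach invariants to singular targets in \cite{BNS}. Integral formulas for vertex functions are due in great generality to Okounkov \cite{Ok20}. Proposition \ref{prop: integral} is a formula of that kind at special K\"ahler parameters, and we prove it directly.

For general quivers, vertex functions have been related to the Coulomb branch through the representation theory of its quantization. See Dinkins, Karpov and Krylov \cite{DKK} and Botta and Tamagni \cite{BT}. There the vertex function appears at a specialization tying $\hbar$ to $q$, and it is compared with characters or traces of modules. In Theorem \ref{thm: main} the two parameters are independent, and both sides count curves.

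\subsection{Outline of the paper}

In \S\ref{sec: coulomb} we describe $\M$ in coordinates. In \S\ref{sec: discs} we prove Theorem \ref{thm: intro model} and define $V^!$. In \S\ref{sec: isospectral} we prove Theorem \ref{thm: intro half-forms} and compute $V^!$. In \S\ref{sec: quasimaps} we treat the Higgs side, and in \S\ref{sec: mirsym} we compare the two. Appendix \ref{app} works out one smooth and one singular example.

\subsection{Further directions}

Theorem \ref{thm: main} concerns one pair of dual boundary conditions for each orientation and chamber. We do not define counts based at the singular fixed points, which a full analog of the matrix identity in \cite{BD} would require. We also exclude loops, since we use that each summand of $N$ is minuscule.

\subsection{Conventions and notation}

We work over $\C$, and weights are weights of functions. Let $T\subset G$ be the diagonal torus, with coordinates $s_{i,r}$ and Weyl group $W$. The letter $w$ runs over the weights of $N^*$, and $\alpha$ over the roots of $G$. We write $s^\zeta$ for the character $\zeta$, so that $L_\zeta=s^{-\zeta}$. We put $(u)_k=\Phi(u)/\Phi(q^ku)$.

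For symmetric functions we follow \cite{Mac}. In particular $P_\lambda=P_\lambda(\,\cdot\,;q,t)$ is the Macdonald polynomial, and
\[
c_\lambda=\prod(1-q^{\mathsf a}t^{\mathsf l+1}),\qquad c'_\lambda=\prod(1-q^{\mathsf a+1}t^{\mathsf l}),
\]
where $\mathsf a$ and $\mathsf l$ run over the arm and leg lengths of the boxes of $\lambda$. We write $[P_\lambda]f$ for the coefficient of $P_\lambda$ in $f$.

\section{Coulomb branches}\label{sec: coulomb}

\subsection{Polynomial coordinates}

For an arrow $e:i\to j$, the linear functions on $\Hom(V_i,V_j)$ form the representation $a_e\otimes V_i\otimes V_j^*$. Put $V_e=a_e\otimes(\det V_j)^{-1}$, $v_e=1$ and $\tI=I\sqcup E$. Then $G\times A=\prod_{i\in\tI}GL(V_i)$. Since $V_j^*=\Lambda^{v_j-1}V_j\otimes(\det V_j)^{-1}$, we have
\begin{equation}\label{eq: N}
N^*=\bigoplus_{e\in E}\ \bigotimes_{i\in\tI}\Lambda^{k_{ei}}V_i .
\end{equation}
Here $k_{ei}=1$ if $i$ is $e$ or the tail of $e$, $k_{ei}=v_i-1$ if $i$ is the head of $e$, and $k_{ei}=0$ otherwise. Each weight $w$ is now a squarefree monomial in the $s_{i,r}$, $i\in\tI$. Exactly one of its variables belongs to an arrow.

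In these coordinates, the character $m=(\zeta,d)$ is $\prod_{i\in\tI}(\det V_i)^{m_i}$, where
\begin{equation}\label{eq: m}
m_e=d_e,\qquad m_j=\zeta_j+\sum_{e\text{ with head }j}d_e .
\end{equation}

\subsection{The Coulomb branch}

Let $\mathbb A$ be the affine space of tuples $(Q_i,R_i)_{i\in\tI}$ of polynomials in a variable $y$, with $Q_i$ monic of degree $v_i$ and $\deg R_i<v_i$. Let $\cZ\subset\mathbb A$ be the open set where $Q_i$ and $R_i$ are coprime for all $i$. Let $\mathfrak c$ be the space of tuples $(Q_i)$. We write $y_{i,r}$ for the roots of $Q_i$ and put $R_{i,r}=R_i(y_{i,r})$. A weight $w=\prod s_{i,r}$ gives a linear form $y_w=\sum y_{i,r}$.

The variety $\cZ$ is the Coulomb branch of $(G\times A,0)$, see \cite[Theorem 3.1]{BFN2}. Replacing $N$ by $N^*$ does not change the Coulomb branch. We use only the following facts about $\M$.

\begin{proposition}[{\cite[\S\S4--6]{BFN}}]\label{prop: BFN}
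The variety $\M$ is affine, irreducible, normal, and flat over $\mathfrak c$. There is a morphism $\cZ\to\M$ over $\mathfrak c$ with the following properties.
\begin{enumerate}
\item It is an isomorphism over the locus where no $y_w$ vanishes.
\item Over the locus where each $Q_i$ has simple roots, and after ordering the roots, $\cO(\M)$ is spanned over the functions on the base by
\[
\prod_{i,r}R_{i,r}^{\delta_{i,r}}\ \prod_w y_w^{\max(0,-\pr w\delta)},\qquad \delta_{i,r}\in\Z .
\]
\end{enumerate}
\end{proposition}

Let $\mathfrak c^\bullet$ be the union of the locus in (1) and the locus where the roots are simple and exactly one $y_w$ vanishes. Its complement has codimension at least two. By flatness, the same holds for its preimage $\M^\bullet$ in $\M$.

\begin{lemma}\label{lem: local}
The inclusion $\cZ\subset\mathbb A$ extends to a morphism $\rho:\M\to\mathbb A$, and $\rho^{-1}(\cZ)=\cZ$. The open set $\M^\bullet$ is smooth, and $\partial=\M^\bullet\setminus\cZ$ is a smooth divisor in it. At a point of $\partial$ with $y_w=0$, the function $R_{i,r}$ is a local equation of $\partial$ if $s_{i,r}$ divides $w$, and is a unit otherwise.
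\end{lemma}

\begin{proof}
By Proposition \ref{prop: BFN}, the coefficients of $R_i$ are regular on $\M^\bullet$. By normality they are regular on $\M$. The map $\cZ\to\rho^{-1}(\cZ)$ is a section of a birational morphism, hence an isomorphism.

Suppose that only $y_w$ vanishes, and that $w$ belongs to the arrow $e$. By (2), the ring $\cO(\M)$ is locally generated over the base by $u=R_e$, by $u'=y_w/u$, and by invertible elements. The latter are the $R_{i,r}/u$ with $s_{i,r}\mid w$ and the remaining $R_{i,r}$. The only relation is $uu'=y_w$, and $\partial=\{u=0\}$.
\end{proof}

\section{Discs and the Coulomb vertex function}\label{sec: discs}

\subsection{Spaces of discs}

The torus $(\C^\times)^{\tI}$ acts on $\M$ by scaling the $R_i$. The Whittaker section is $\{R_i=1\}$, and its origin is $(y^{v_i},1)_{i\in\tI}$. Thus
\[
\gamma_m(x)=(y^{v_i},x^{m_i})_{i\in\tI}.
\]
This lies in $\cZ$ for $x\ne0$.

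Let $B$ be the Banach algebra of functions that are continuous on $|x|\le1$ and holomorphic inside. A \emph{disc} in an affine variety is a $B$-valued point. A disc in $\M$ with boundary near $\gamma_m$ is determined by its image in $\mathbb A(B)$. If such images converge to a point near $\gamma_m$, then the boundary loops converge in $\cZ$. By the maximum principle, the discs then converge to a disc in $\M$.

\begin{definition}
The space $\Disc_m$ is the germ at $\gamma_m$ of the closure of the set of discs contained in the smooth locus of $\M$.
\end{definition}

It is empty if some $m_i<0$, so assume $m_i\ge0$. We let $\C^\times_q\times\C^\times_t$ act by giving $x,y,Q_i,R_i$ the weights $q^{-1},t,t^{v_i},q^{-m_i}$. Its compact subtorus fixes $\gamma_m$ and preserves $\Disc_m$. Put
\[
\lambda_i=(m_i^{v_i}),\qquad n_i=m_iv_i,\qquad n=\sum_{i\in\tI}n_i,\qquad \cH=\prod_{i\in\tI}\Hilb^{n_i}(\C^2).
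\]
Let $o\in\cH$ be the tuple of ideals $(x^{m_i},y^{v_i})$.

The \emph{tail} of an element of $B[y]$ is its part of degree at least $m_i$ in $x$ and less than $v_i$ in $y$. Let $B_m$ be the Banach space of tails of all the $Q_i$ and $R_i$.

\begin{lemma}\label{lem: weierstrass}
Sending $(Q_i,R_i)_i$ to the ideals $(Q_i,R_i)$ and the tails is an equivariant isomorphism from a neighborhood of $\gamma_m$ in $\mathbb A(B)$ to an open subset of $\cH\times B_m$.
\end{lemma}

\begin{proof}
We treat one index $i$ and drop it. For an ideal $J$ near $o$, the monomials $x^jy^l$ with $j<m$, $l<v$ form a basis modulo $J$. Let $\mathrm r_J$ denote the remainder in this basis. Consider the map
\[
(J,f,g)\longmapsto(Q,R)=\bigl(y^v+f-\mathrm r_J(y^v+f),\ g-\mathrm r_J(g)\bigr).
\]
A tangent vector to the Hilbert scheme at the complete intersection $o$ is given by arbitrary values on the two generators. So the differential at $(o,0,x^m)$ is invertible, and the map is a local isomorphism.

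By construction $(Q,R)\subset J$. Multiplication by $R$ on $B[y]/Q\cong B^v$ is a small perturbation of multiplication by $x^m$, so its cokernel has dimension $mv$. Hence $(Q,R)=J$.
\end{proof}

\subsection{The finite dimensional model}

A \emph{particle} of flavor $e\in E$ consists of a number $x_p\in\C$ and, for each $i\in\tI$, a set of $k_{ei}$ points on the vertical line $x=x_p$. We call these points its \emph{legs} of color $i$. We require the $y$-coordinates of all the legs to sum to zero. A particle has exactly one leg whose color is an arrow, its \emph{flavor leg}.

Call $m$ \emph{balanced} if $n_i=\sum_ek_{ei}m_e$ for all $i$. In that case, a \emph{configuration} consists of $m_e$ particles of flavor $e$ for each $e$, with all the $x_p$ distinct. Collecting the legs of each color gives a point of $\cH$, which determines the configuration. Let $D_m\subset\cH$ be the closure of the set of configurations. It is irreducible of dimension $n$.

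\begin{theorem}\label{thm: model}
If $m$ is not balanced, then $\Disc_m$ is empty. Otherwise, Lemma \ref{lem: weierstrass} identifies $\Disc_m$ with the germ of $D_m\times B_m$.
\end{theorem}

\begin{proof}
Take a disc in the smooth locus near $\gamma_m$. Since $\M$ is affine, finitely many global vector fields span the tangent space along the disc. Apply their flows for small generic times. By Sard's theorem, the disc then lies in $\M^\bullet$ and meets $\partial$ transversally. By Lemma \ref{lem: local}, each intersection point contributes one particle to the ideals $(Q_i,R_i)$, and there are no other common zeros. So $m$ is balanced and the ideals form a configuration. This gives $\Disc_m\subset D_m\times B_m$.

Conversely, fix a configuration near $o$. As the tails vary, the polynomials $Q_i(x_p,y)$ vary freely among monic polynomials that vanish at the legs of $p$. Those legs determine a weight $w$ with $y_w(x_p)=0$. By \eqref{eq: N}, no other weight divides $w$, so every other form $y_{w'}$ involves a free root. Hence $Q(x_p)\in\mathfrak c^\bullet$ for general tails, and the roots at $x_p$ are simple.

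Away from the $x_p$, the pair $(Q,R)$ maps the disc to $\cZ$. The ideals $(Q_i,R_i)$ are reduced, so $\prod R_{i,r}^{\delta_{i,r}}$ has order $\pr w\delta$ at $x_p$. All the functions in Proposition \ref{prop: BFN}(2) are therefore holomorphic at $x_p$. We obtain a disc in $\M^\bullet$, which is smooth. Such points are dense in $D_m\times B_m$.
\end{proof}

\subsection{Half-forms and the vertex function}

Let $m$ be balanced. Number the particles of each flavor, and the legs of each color in each particle. This defines a Galois cover of the set of configurations, with group
\[
\fS=\prod_{e\in E}\Bigl(\prod_{i\in\tI}S_{k_{ei}}\Bigr)\wr S_{m_e}.
\]
Let $\varepsilon$ be the character of $\fS$ that restricts to the sign on each of these symmetric groups. Let $\widetilde\cW$ be the normalization of $D_m$ in this cover. Let $\cS$ be the $\varepsilon$-isotypic part of the pushforward of $\cO_{\widetilde\cW}$ to $D_m$. It is a reflexive sheaf of rank one on the normalization of $D_m$. With $|d|=\sum_ed_e$, define
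\begin{equation}\label{eq: kappa}
\hat\cO=\kappa\otimes\cS,\qquad \kappa^2=(qt)^{-|d|}\prod_{i\in\tI}q^{n(\lambda_i')}\,t^{\,n_i-n(\lambda_i)} .
\end{equation}
Theorem \ref{thm: half-forms} shows that $\hat\cO$ is an equivariant square root of the canonical sheaf. As usual in $K$-theoretic curve counting, the square root is a choice, and $\varepsilon$ makes that choice.

The local character of an equivariant coherent sheaf $\mathcal F$ on $\cH$ is
\[
\ch\mathcal F=\frac{\sum_j(-1)^j\operatorname{Tor}_j(\mathcal F,\cO_o)}{\Lambda_{-1}(T^*_o\cH)} .
\]
Half-forms on a line with coordinate of weight $u$ have character $(u^{-1/2}-u^{1/2})^{-1}$. The coordinates on $B_m$ have the same weights as those on $\Disc_0=B_0$, except that the weights $q^jt^l$ with $0\le j<m_i$ and $1\le l\le v_i$ are missing. The ratio of the characters of half-forms on $\Disc_m$ and $\Disc_0$ is therefore the following.

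\begin{definition}\label{def: vertex}
If $\Disc_m$ is empty, put $V^!_m=0$. Otherwise put
\[
V^!_m=\ch(\hat\cO)\prod_{i\in\tI}\prod_{l=1}^{v_i}\prod_{j=0}^{m_i-1}\Bigl((q^jt^l)^{-1/2}-(q^jt^l)^{1/2}\Bigr).
\]
\end{definition}

If $\gamma_m$ extends to a disc in the smooth locus, then $\Disc_m$ is smooth. In that case $V^!_m$ is the usual symmetrized localization weight of a fixed quasimap. See \S\ref{app: P1} for an example.

\section{Isospectral Hilbert schemes}\label{sec: isospectral}

\subsection{Recollections}

The isospectral Hilbert scheme $\mathsf X_c$ is the reduced fiber product of $\Hilb^c(\C^2)$ and $(\C^2)^c$ over the symmetric power. We use the following results.

\begin{enumerate}
\item[(H1)] The variety $\mathsf X_c$ is Gorenstein of dimension $2c$, and it is finite and flat over $\Hilb^c(\C^2)$. Near any point it is a product of smaller isospectral Hilbert schemes, one for each point of the support \cite{Hai}.
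\item[(H2)] Let $\mathsf R_\lambda$ be the ring of functions on the fiber over the monomial ideal of $\lambda$. Its socle is a sign representation of weight $q^{-n(\lambda')}t^{n(\lambda)}$. Its Frobenius character is the modified Macdonald polynomial \cite{Hai}
\[
\tilde H_\lambda[s;q^{-1},t]=q^{-n(\lambda')}c_\lambda\;\omega\bigl(P_\lambda[s/(1-t)]\bigr).
\]
The cotangent weights of the Hilbert scheme at this ideal are $q^{\mathsf a}t^{\mathsf l+1}$ and $q^{-\mathsf a-1}t^{-\mathsf l}$.
\item[(H3)] Define the \emph{height} of a punctual subscheme to be the length of its intersection with the vertical line through its support. The subschemes of length $c$ and height $h$ at a given point form a finite union of affine cells of dimension $c-h$ \cite{ES,CV}.
\end{enumerate}

Subschemes of height one lie on graphs $y=f(x)$. Near such a subscheme, $\mathsf X_c$ is smooth. Its coordinates are $x_1,\dots,x_c$ and the coefficients of a polynomial $f$ of degree less than $c$.

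\subsection{A complete intersection}

Let $m$ be balanced. Index the $n_i$ points of $\mathsf X_{n_i}$ by the numbered legs of color $i$. Define $\cW\subset\prod_i\mathsf X_{n_i}$ by the equations
\begin{equation}\label{eq: W}
x_\ell=x_p\quad(\ell\text{ a leg of }p),\qquad\sum_{\ell\text{ a leg of }p}y_\ell=0,
\end{equation}
for every particle $p$, where $x_p$ is the $x$-coordinate of the flavor leg. There are $n$ nontrivial equations. The group $\fS$ acts on $\cW$, and the projection $\pi:\cW\to\cH$ is finite and invariant.

The numbered configurations form a smooth irreducible open subset $\cW^\circ\subset\cW$, on which $\fS$ acts freely. Let $\overline\cW$ be its closure. The normalization of $\overline\cW$ is $\widetilde\cW$.

We attach the following data to a point of $\cW$.
\begin{itemize}
\item A \emph{class} $u$ is a maximal set of legs of the same color and position. It carries a punctual subscheme $S_u$ of length $|u|$ and height $h_u$.
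\item The \emph{type} of a particle $p$ is the vector $\tau_p$, where $\tau_p(u)$ is the number of legs of $p$ in the class $u$.
\item A \emph{cluster} $C$ is a maximal set of particles with the same $x_p$. Its \emph{rank} $r_C$ is the dimension of the span of their types.
\end{itemize}
The entries of a type at the classes of flavor legs sum to one. In particular, proportional types are equal. Locally, $\cW$ and $\overline\cW$ are products over the clusters.

\begin{lemma}\label{lem: strata}
Fix the classes, the clusters, and the cell of each $S_u$. The resulting stratum of $\cW$ is empty, or it is irreducible of dimension
\[
n-\sum_C(r_C-1)-\sum_u(h_u-1).
\]
Consequently \eqref{eq: W} is a regular sequence, and $\cW$ is Gorenstein of pure dimension $n$.
\end{lemma}

\begin{proof}
Each cluster has one $x$-coordinate. Each class has one $y$-coordinate $y_u$, and the equations $\sum_u\tau_p(u)y_u=0$ have rank $\sum_Cr_C$. By (H3), the subschemes $S_u$ contribute $\sum_u(|u|-h_u)$ parameters. Since $\sum_u|u|=n$, this gives the formula. Thus $n$ equations cut out a scheme of dimension at most $n$ in a Gorenstein variety of dimension $2n$.
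\end{proof}

Suppose that all heights at $\xi\in\cW$ equal one. Near $\xi$, the scheme $\cW$ has coordinates $x_p$ and $f_u$, and equations
\[
g_{\tau_p}(x_p)=0,\qquad\text{where }g_\tau=\sum_u\tau(u)f_u .
\]

\begin{lemma}\label{lem: graphs}
Let $\xi$ be such a point.
\begin{enumerate}
\item Suppose that some $\tau_p(u)\ge2$, or that two particles $p,p'$ have the same type $\tau$ and $g_\tau'(x_p)\neq0$. Then an element $\sigma\in\fS$ with $\varepsilon(\sigma)=-1$ acts trivially on $\cW$ near $\xi$. In particular $\xi\notin\overline\cW$.
\item If $\xi\in\overline\cW$ and all $r_C\le2$, then $\overline\cW$ is smooth at $\xi$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) In the first case, exchange two legs of $p$ in the class $u$. This fixes all the coordinates. In the second case, $(g_\tau(x_p)-g_\tau(x_{p'}))/(x_p-x_{p'})$ is a unit, so $x_p=x_{p'}$ on $\cW$ near $\xi$. Take the involution that exchanges $p$ and $p'$ and preserves the classes.

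(2) By (1), all types have entries $0$ and $1$. The types in a cluster lie on an affine line, which contains at most two such vectors. Different clusters involve different classes. Hence the distinct types are linearly independent.

Consider the locus where each $g_\tau$ is divisible by $\prod_{\tau_p=\tau}(x-x_p)$. For fixed $(x_p)$ these are linear conditions on $(f_u)$, and they are independent. Indeed, we can choose polynomials $f_u$ that give the $g_\tau$ any prescribed values. Reducing $f_u$ modulo $\prod_{\ell\in u}(x-x_\ell)$ does not change the relevant remainders. So the locus is a vector bundle over the space of the $x_p$. It agrees with $\cW^\circ$ where the $x_p$ are distinct, and therefore it equals $\overline\cW$ near $\xi$.
\end{proof}

\begin{lemma}\label{lem: components}
A general point of any component of $\cW$ other than $\overline\cW$ satisfies the hypothesis of Lemma \ref{lem: graphs}(1).
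\end{lemma}

\begin{proof}
By Lemma \ref{lem: strata}, it is a general point of a stratum with all $r_C=h_u=1$. This stratum is not $\cW^\circ$. So either some $\tau_p(u)\ge2$, or some cluster has several particles, all of one type $\tau$. In the second case their flavor legs form a class of size at least two. The slope of its graph is a free parameter on the stratum, so $g'_\tau(x_p)\ne0$.
\end{proof}

\begin{lemma}\label{lem: R1}
The variety $\overline\cW$ is smooth in codimension one.
\end{lemma}

\begin{proof}
Let $\xi$ be a general point of a prime divisor in $\overline\cW$. Its stratum has dimension at least $n-1$. If all heights equal one, then all $r_C\le2$ and Lemma \ref{lem: graphs}(2) applies.

Otherwise one class $u_0$ has height two, all other heights and all ranks equal one, and the whole stratum lies in $\overline\cW$. Lemma \ref{lem: graphs}(2) handles the clusters not involving $u_0$. Let the remaining cluster consist of $c$ particles of type $\tau$.

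The ring $\cO_{S_{u_0}}$ is generated by $1$ and $y$ over $\C[x]$. So near $\xi$, the subscheme deforming $S_{u_0}$ lies on a curve
\[
y^2=b_1(x)y+b_0(x),
\]
where the polynomials $b_0,b_1$ depend holomorphically on that subscheme alone. On $\cW^\circ$, the legs of a particle that belong to $u_0$ are distinct points of this curve on one vertical line. Hence $\tau(u_0)\le2$. Put $g=\sum_{u\ne u_0}\tau(u)f_u$.

If $\tau(u_0)=1$, then on $\cW^\circ$ the subscheme deforming $S_{u_0}$ lies on the graph $y=-g(x)$. This is a closed condition, so it holds at $\xi$. This contradicts $h_{u_0}=2$.

Thus $\tau(u_0)=2$, and $u_0$ is not the class of the flavor legs. On $\cW^\circ$, the numbers $x_p$ in the cluster are distinct roots of $b_1+g$. If $c\ge2$, then $b_1+g$ has a double root at $x_p$ for every point of the stratum near $\xi$. This is impossible, because we may vary the slope of the flavor class alone.

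So $c=1$. For a single particle, all the subschemes lie on one vertical line. Then $\overline\cW$ is the affine space with coordinates $x_p$ and $y_\ell$, subject to $\sum_\ell y_\ell=0$.
\end{proof}

\begin{theorem}\label{thm: half-forms}
We have $\cS=(\pi_*\cO_\cW)^\varepsilon$. The sheaf $\hat\cO$ is Cohen--Macaulay, and near $o$ there is an equivariant isomorphism $\mathcal Hom(\hat\cO,\omega_{D_m})\cong\hat\cO$.
\end{theorem}

\begin{proof}
The sheaf $(\pi_*\cO_\cW)^\varepsilon$ is a direct summand of $\pi_*\cO_\cW$, so it is Cohen--Macaulay of pure dimension $n$. Consider its restriction map to $\cS$.

By Lemmas \ref{lem: graphs}(1) and \ref{lem: components}, an $\varepsilon$-isotypic function vanishes near a general point of every component other than $\overline\cW$. Also $\cW$ is reduced along $\cW^\circ$. So the kernel is supported in dimension less than $n$, and hence it is zero. By Lemma \ref{lem: R1}, the map is surjective in codimension one. Its source is Cohen--Macaulay and its target is torsion free, so it is an isomorphism.

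By (H1), (H2) and duality for finite maps, the dualizing sheaf of $\prod_i\mathsf X_{n_i}$ has a generator over a neighborhood of $o$ of weight
\[
\prod_i(t/q)^{n_i}q^{n(\lambda_i')}t^{-n(\lambda_i)} .
\]
The group $\fS$ acts on it by the sign of the permutation of all legs. The equations \eqref{eq: W} span the representation
\begin{equation}\label{eq: Eq}
\mathsf E=q^{-1}\bigl(\C^{\rm legs}-\C^{\rm particles}\bigr)+t\,\C^{\rm particles}.
\end{equation}
Its determinant is $q^{|d|-n}t^{|d|}$ times the same sign. By adjunction, $\omega_\cW$ has an $\fS$-invariant generator of weight $\kappa^2$. Now take $\varepsilon$-isotypic parts in
\[
\mathcal Ext^n_\cH(\pi_*\cO_\cW,\omega_\cH)=\pi_*\omega_\cW .
\]
This gives $\mathcal Hom(\cS,\omega_{D_m})\cong\kappa^2\otimes\cS$, which is the last claim.
\end{proof}

\subsection{The character of half-forms}

Consider the kernel
\begin{equation}\label{eq: Pi}
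\Pi=\prod_w\frac{\Phi(tw)}{\Phi(w)}=\exp\Bigl(\sum_{e\in E}\sum_{k\ge1}\frac1k\,\frac{1-t^k}{1-q^k}\;p_k\Bigl[\prod_{i\in\tI}\mathsf e_{k_{ei}}(s_i)\Bigr]\Bigr),
\end{equation}
where $\mathsf e_k$ is the elementary symmetric function. Let $C(m)$ be the coefficient of $\prod_{i\in\tI}P_{\lambda_i}(s_i)$ in $\Pi$, with $C(m)=0$ if some $m_i<0$. Since $\lambda_i$ has at most $v_i$ rows, we may compute this coefficient in $v_i$ variables or in infinitely many.

\begin{theorem}\label{thm: character}
For every $m=(\zeta,d)$, we have $V^!_m=\bigl(-(q/t)^{1/2}\bigr)^{|d|}\,C(m)$.
\end{theorem}

\begin{proof}
If $m$ is not balanced, then $C(m)=0$ by homogeneity. So assume that it is balanced.

Let $\sigma\in S_c$ and $|\lambda|=c$. Let $k$ run over the cycle lengths of $\sigma$, and let $\langle\,,\rangle$ be the Hall pairing. By (H2) and the norm formula for $P_\lambda$,
\begin{gather*}
\tr(\sigma,\mathsf R_\lambda)=\frac{q^{-n(\lambda')}c_\lambda\operatorname{sgn}(\sigma)\pr{P_\lambda}{p_\sigma}}{\prod_k(1-t^k)},\qquad
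[P_\lambda]p_\sigma=\frac{c_\lambda}{c'_\lambda}\pr{P_\lambda}{p_\sigma}\prod_k\frac{1-q^k}{1-t^k},\\
\Lambda_{-1}(T^*_\lambda\Hilb^c)=(-q)^{-c}q^{-n(\lambda')}t^{-n(\lambda)}c_\lambda c'_\lambda .
\end{gather*}
Together these give
\begin{equation}\label{eq: trace}
\frac{\tr(\sigma,\mathsf R_\lambda)}{\Lambda_{-1}(T^*_\lambda\Hilb^c)}=\frac{t^{n(\lambda)}}{c_\lambda}\,\frac{[P_\lambda]p_\sigma}{\det(1-q^{-1}\sigma\mid\C^c)} .
\end{equation}

By Lemma \ref{lem: strata}, the Koszul complex of $\mathsf E$ resolves $\cO_\cW$. Its terms are locally free over $\cH$ by (H1). By \eqref{eq: Eq}, for $\sigma\in\fS$,
\[
\tr(\sigma,\Lambda_{-1}\mathsf E)=\det(1-q^{-1}\sigma\mid\C^{\rm legs})\prod_k\frac{1-t^k}{1-q^{-k}},
\]
where $k$ now runs over the cycle lengths of $\sigma$ on particles. The determinant cancels those in \eqref{eq: trace}. Let $\sigma_i$ be the permutation induced on the legs of color $i$. Then Theorem \ref{thm: half-forms} gives
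\[
\ch\cS=\prod_i\frac{t^{n(\lambda_i)}}{c_{\lambda_i}}\cdot\Bigl[\prod_iP_{\lambda_i}\Bigr]\ \frac1{|\fS|}\sum_{\sigma\in\fS}\varepsilon(\sigma)\prod_ip_{\sigma_i}(s_i)\prod_k\frac{1-t^k}{1-q^{-k}} .
\]

A cycle of $k$ particles of flavor $e$ has a monodromy in $\prod_iS_{k_{ei}}$. Averaging over it with signs yields $p_k[\prod_i\mathsf e_{k_{ei}}(s_i)]$. The remaining factor of this cycle is
\[
(-1)^{k-1}\frac{1-t^k}{1-q^{-k}}=(-q)^k\,\frac{1-t^k}{1-q^k}.
\]
By the exponential formula, the average over $\fS$ is $(-q)^{|d|}$ times the part of \eqref{eq: Pi} of degree $d$ in the variables $s_e$. Hence
\[
\ch\cS=(-q)^{|d|}\,C(m)\prod_i\frac{t^{n(\lambda_i)}}{c_{\lambda_i}} .
\]
In particular $C(m)=0$ if $o\notin D_m$. The product in Definition \ref{def: vertex} equals $\prod_ic_{\lambda_i}q^{-n(\lambda_i')/2}t^{-(n(\lambda_i)+n_i)/2}$. Multiplying by it and by $\kappa$ proves the theorem.
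\end{proof}

\section{Quasimaps and vertex functions}\label{sec: quasimaps}

\subsection{Localization formula}

Let $\zeta$ be generic and put $t=q\hbar$. The vertex function $V^X(z)$ is the generating series of pushforwards to $X$ of the symmetrized virtual structure sheaves of quasimaps from $\mathbb P^1$ that are nonsingular at $\infty$ \cite[\S7.2]{Ok17}. The torus $\C^\times_\hbar$ scales the cotangent directions, and $Y$ is a component of its fixed locus.

Let $\delta$ be a cocharacter of $T$. For a representation $U$, let $U_\delta$ be the subspace on which all coordinates of weight $b$ with $\pr b\delta<0$ vanish. It is preserved by the parabolic subgroup $G_\delta$ with Lie algebra $\mathfrak g_\delta$. The $\C^\times_q\times\C^\times_\hbar$-fixed quasimaps with value in $Y$ form the varieties
\[
F_\delta=(N_\delta\cap N^{ss})/G_\delta,
\]
where $\delta$ is taken up to $W$, see \cite{Webb}. For $k\in\Z$ put
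\[
\{u\}_k=\frac{\Phi(u)\,\Phi(tq^{-k}u)}{\Phi(tu)\,\Phi(q^{-k}u)}=t^k\,\frac{(\hbar^{-1}u^{-1})_k}{(qu^{-1})_k}.
\]
For $k<0$ this has a factor $1-u$, and $\{u\}'_k$ denotes the result of removing it. For $k\ge0$ put $\{u\}'_k=\{u\}_k$. The removed factors account for the fixed part of the virtual tangent space relative to $Y$. Virtual localization gives
\begin{equation}\label{eq: vertex}
V^X(z)|_Y=\sum_{\delta \bmod W}z^\delta\,\mathrm{ev}_*\Bigl(\prod_w\{w\}'_{\pr w\delta}\Big/\prod_\alpha\{\alpha\}'_{\pr\alpha\delta}\Bigr),
\end{equation}
where $\mathrm{ev}:F_\delta\to Y$ and $z^\delta=\prod_{i,r}z_i^{\delta_{i,r}}$. Other choices of polarization rescale the $z_i$ by signs and powers of $q^{1/2}$ and $\hbar^{1/2}$. We fix the normalization \eqref{eq: vertex}.

\subsection{Abelianization}

We need a parabolic version of Martin's formula \cite{Mar}.

\begin{lemma}\label{lem: martin}
Let $G'\subset G$ be a Levi subgroup containing $T$. Let $U$ be a representation of $G'\times A$ whose $T$-weights lie in an open half-space. Assume that $G'$ and $T$ act freely on their $\zeta$-semistable loci. Let $W'_\delta$ be the stabilizer of $\delta$ in the Weyl group $W'$ of $G'$. Then, for every $W'_\delta$-invariant Laurent polynomial $\eta$,
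\[
\chi\bigl((U_\delta\cap U^{ss})/G'_\delta,\ \eta\bigr)=\frac1{|W'_\delta|}\,\chi\Bigl(U_\delta\git T,\ \eta\prod_{\pr\alpha\delta\ge0}(1-\alpha)\Bigr),
\]
where $\alpha$ runs over the roots of $G'$.
\end{lemma}

\begin{proof}
First let $\delta=0$, and replace $\eta$ by $s^{-k\zeta}\eta$. For $k\gg0$, Serre vanishing and the Weyl integration formula identify both sides with the same constant term. Both sides satisfy a linear recurrence in $k$ with invertible extreme coefficients, since the quotients are projective. So they also agree at $k=0$.

In general, the left side is computed on the zero locus of a regular section of $U/U_\delta$ in the flag bundle $U^{ss}/G'_\delta$. The pushforward of $\eta$ to $U\git G'$ is therefore
\[
\sum_{\sigma\in W'/W'_\delta}\sigma\Bigl(\eta\prod_{\pr b\delta<0}(1-b)\Big/\prod_{\pr\alpha\delta<0}(1-\alpha)\Bigr),
\]
where $b$ runs over the weights of $U^*$. Apply the case $\delta=0$. The product $\prod_{\pr b\delta<0}(1-b)$ is the class of $U_\delta\git T$ in $U\git T$, and the formula follows.
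\end{proof}

\subsection{The constant term formula}

Put
\[
F(s)=\Bigl(\frac{\Phi(q)}{\Phi(t)}\Bigr)^{\dim T}\prod_\alpha\frac{\Phi(\alpha)}{\Phi(t\alpha)}\prod_w\frac{\Phi(tw)}{\Phi(w)} .
\]
We expand it in $q$, $t$ and $a$, and write $\CT$ for the constant term in the variables of $T$.

\begin{proposition}\label{prop: integral}
For generic $\zeta$, the left side below converges in $\mathbb Q(t,a)[[q]]$, and
\[
\chi\bigl(Y,L_\zeta\otimes\Gamma\otimes V^X(q^\zeta)|_Y\bigr)=\frac1{|W|}\CT\bigl[s^{-\zeta}F(s)\bigr].
\]
\end{proposition}

\begin{proof}
\textbf{Step 1:} We write the constant term as an Euler characteristic. Discard from $F$ all factors that contain $q^j$ with $j\ge k$. This changes the right side by $O(q^k)$. Let $U=N\oplus\mathfrak g$, where the coordinates on $\mathfrak g$ have an extra weight $t$. The denominator of the truncated $F$ is $\prod_b(1-b)$, where $b$ runs over the coordinates on $U\otimes\C[x]/x^k$. The $T$-weight of each monomial in the numerator is that of a product of distinct coordinates $b$.

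By genericity, $T$ acts freely on the semistable locus of $U\otimes\C[x]/x^k$. Let $\mathcal Y_k$ be the quotient. We claim that the truncated constant term is the Euler characteristic on $\mathcal Y_k$ of $s^{-\zeta}$ times the numerator. As in \cite{Tel00}, the difference is a sum of $T$-invariants in the local cohomology along the unstable strata. Such a stratum has a cocharacter $\sigma$ with $\pr\zeta\sigma>0$, and its local cohomology has $\sigma$-weights at most $-\sum_{\pr b\sigma>0}\pr b\sigma$. After multiplication by the numerator and by $s^{-\zeta}$, all the weights are negative. So there are no invariants.

\textbf{Step 2:} We localize on $\mathcal Y_k$ with respect to $\C^\times_q\times\C^\times_t$. A fixed component is labeled by cocharacters $\delta,\nu$ of $T$, and on it $s$ is replaced by $q^{-\delta}t^{-\nu}s$. Let $U^\nu\subset U$ be the subspace with the coordinates $w$ such that $\pr w\nu=0$ and the coordinates $t\alpha$ such that $\pr\alpha\nu=1$. It is a representation of the centralizer $G^\nu$. Its weights lie in an open half-space, because the quiver has no oriented cycles. For large $k$, the component is $U^\nu_\delta\git T$.

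If the component is nonempty, then $\zeta$ is a positive combination of a basis of weights $b$ of $(U^\nu)^*$ with $\pr b\delta\ge0$. Thus $\pr\zeta\delta\ge0$, and only finitely many pairs $(\delta,\nu)$ have $\pr\zeta\delta$ below a given bound, independently of $k$. The factors of $F$ that involve $q$ pair up into ratios with the same power of $q$ in the numerator and denominator. These ratios have no pole at $q=0$. So the component contributes $O(q^{\pr\zeta\delta})$, and we may let $k\to\infty$ term by term.

Define $\eta_{\delta,\nu}$ by
\[
F(q^{-\delta}t^{-\nu}s)=\eta_{\delta,\nu}\prod_{\pr\alpha\nu=0,\ \pr\alpha\delta\ge0}(1-\alpha)\Big/\prod_b(1-b),
\]
where $b$ runs over the $T\times A$-weights of the coordinates on $U^\nu_\delta$. Every denominator in $\eta_{\delta,\nu}$ has a nontrivial $(q,t)$-weight. We may therefore expand in $q$ and $t$ and apply Lemma \ref{lem: martin}. The $W$-orbit of $(\delta,\nu)$ contributes
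\begin{equation}\label{eq: contribution}
q^{\pr\zeta\delta}t^{\pr\zeta\nu}\,\chi\bigl((U^\nu_\delta\cap(U^\nu)^{ss})/G^\nu_\delta,\ s^{-\zeta}\eta_{\delta,\nu}\bigr)
\end{equation}
to the right side of the proposition.

\textbf{Step 3:} We show that \eqref{eq: contribution} vanishes for $\nu\ne0$. The class $\eta_{\delta,\nu}$ has the factor $\prod(1-w)$, taken over the weights with $\pr w\nu=1$ and $\pr w\delta\ge0$. This is the Koszul class of a vector bundle with the section $(\mathbf n,\phi)\mapsto\phi\cdot\mathbf n$, where $\mathbf n\in N$ and $\phi\in\mathfrak g$. It suffices to show that this section has no zeros.

The pair $(\mathbf n,\phi)$ is a representation of the quiver with a loop added at each vertex of $I$. Its Harder--Narasimhan filtration is unique, so it is graded by $\nu$. Thus $G^\nu$-semistability of the pair implies $G$-semistability. If $\phi\cdot\mathbf n=0$, then $\phi$ is an endomorphism of $\mathbf n$ and preserves the Harder--Narasimhan filtration of $\mathbf n$. So $\mathbf n$ itself is semistable, and its stabilizer is trivial. But $\nu\neq0$ fixes $\mathbf n$, a contradiction.

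\textbf{Step 4:} Let $\nu=0$. Since $\Omega_Y=N^*-\mathfrak g$, we have $F(s)=\Gamma\prod_\alpha(1-\alpha)/\prod_w(1-w)$. Hence
\[
\eta_{\delta,0}=\Gamma\prod_w\{w\}'_{\pr w\delta}\Big/\prod_\alpha\{\alpha\}'_{\pr\alpha\delta}.
\]
So \eqref{eq: contribution} is the term $\delta$ of \eqref{eq: vertex} at $z=q^\zeta$, paired with $L_\zeta\otimes\Gamma$.
\end{proof}

\section{Mirror symmetry}\label{sec: mirsym}

\begin{theorem}\label{thm: mirsym}
Let $t=q\hbar$. For every $\zeta\in\Z^I$,
\begin{equation}\label{eq: mirsym}
\frac1{|W|}\CT\bigl[s^{-\zeta}F(s)\bigr]=\Gamma^!\,V^!_\zeta(-\hbar^{1/2}a).
\end{equation}
If $\zeta$ is generic, both sides equal $\chi\bigl(Y,L_\zeta\otimes\Gamma\otimes V^X(q^\zeta)|_Y\bigr)$.
\end{theorem}

\begin{proof}
In $v$ variables, $P_{(k^v)}=(s_1\cdots s_v)^k$. By Macdonald's orthogonality and the evaluation of the constant term \cite[VI.9]{Mac}, the functional
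\[
f\longmapsto\frac1{v!}\Bigl(\frac{\Phi(q)}{\Phi(t)}\Bigr)^v\CT\Bigl[(s_1\cdots s_v)^{-k}f\prod_{r\ne r'}\frac{\Phi(s_r/s_{r'})}{\Phi(ts_r/s_{r'})}\Bigr]
\]
on symmetric polynomials equals $\prod_{l=1}^v\Phi(qt^{l-1})/\Phi(t^l)$ times $[P_{(k^v)}]f$. It is zero for $k<0$.

Take the coefficient of $a^d$ on the left side of \eqref{eq: mirsym}, and pass to the coordinates \eqref{eq: N} and \eqref{eq: m}. The result is $\Gamma^!\,C(m)$ for $m=(\zeta,d)$. By Theorem \ref{thm: character}, $C(m)=(-\hbar^{1/2})^{|d|}V^!_m$. This proves \eqref{eq: mirsym}. The last statement is Proposition \ref{prop: integral}.
\end{proof}

\subsection{Generic K\"ahler parameters}

The varieties $X$ and $Y$ depend only on the chamber of $\zeta$.

\begin{corollary}\label{cor: generic z}
The counts $V^!_\zeta$, for $\zeta$ in a chamber, determine the series $\chi(Y,L_{\zeta'}\otimes\Gamma\otimes V^X(z)|_Y)$ in $z$ for every $\zeta'\in\Z^I$.
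\end{corollary}

\begin{proof}
Let $f_\beta(\zeta')\in\mathbb Q(t,a)[[q]]$ be the coefficient of $z^\beta$. Along any line in $\Z^I$, each $q$-coefficient of $f_\beta$ satisfies a linear recurrence with invertible extreme coefficients. We must show that the sums $\sum_\beta q^{\zeta\cdot\beta}f_\beta(\zeta)$ determine such functions $f_\beta$.

Suppose that all these sums vanish, but not all $f_\beta$ do. Choose $\zeta_1$ in the chamber so that $\zeta_1\cdot\beta$ has a unique minimum $\beta_0$ among the $\beta$ with $f_\beta\ne0$. For $\zeta$ in the chamber, $f_{\beta_0}(\zeta+k\zeta_1)$ then tends to zero $q$-adically as $k\to\infty$. So each of its $q$-coefficients vanishes for large $k$. The recurrence gives $f_{\beta_0}=0$, a contradiction.
\end{proof}

\subsection{The cohomological limit}

Fix $\theta>0$ and put $q=e^{-\epsilon}$, $t=e^{-\theta\epsilon}$. The equivariant multiplicity of $D_m$ at $o$ is
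\[
\operatorname{mult}(m)=\lim_{\epsilon\to0}\epsilon^n\ch(\cO_{D_m}).
\]
We set it to zero if $\Disc_m$ is empty. It depends only on the fundamental class of the space of discs, and involves no square root.

\begin{corollary}\label{cor: cohomology}
Let $\mu_\theta$ be the probability measure on the compact subtorus of $T$ proportional to $\prod_\alpha|1-\alpha|^\theta$. For every $\zeta\in\Z^I$ and $|a_e|<1$,
\[
\sum_{m=(\zeta,d)}(-a)^d\operatorname{mult}(m)\prod_{i\in\tI}\prod_{l=1}^{v_i}\prod_{j=0}^{m_i-1}(j+l\theta)=\int s^{-\zeta}\prod_w(1-w)^{-\theta}\,d\mu_\theta .
\]
\end{corollary}

\begin{proof}
The sheaf $\hat\cO$ has rank one on $D_m$, so $\epsilon^n\ch(\hat\cO)$ also tends to $\operatorname{mult}(m)$. By Theorem \ref{thm: character}, the left side is the limit of $\sum_dC(m)a^d$. In this limit $\Pi$ becomes $\prod_w(1-w)^{-\theta}$. The $P_\lambda$ become Jack polynomials, which are orthogonal for $\mu_\theta$ \cite[VI.10]{Mac}. This gives the right side.
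\end{proof}

\appendix
\section{Mirror symmetry for $T^*\mathbb P^1$ and the $D_4$ surface}\label{app}

\subsection{A smooth example}\label{app: P1}

Take one vertex with $v=1$ and two arrows to $\infty$. For $\zeta>0$ we have $X=T^*\mathbb P^1$ and $Y=\mathbb P^1$. Here $\M=\C^2\times\C^2\times T^*\C^\times$, and $m$ is balanced when $d_1+d_2=\zeta$.

In each factor $\C^2$, the loop is $(u,u')=(x^{d_e},0)$. Compared with the constant loop, the space of nearby discs gains coordinates of weights $q^{-1},\dots,q^{-d_e}$. It loses coordinates of weights $t,\dots,tq^{d_e-1}$. Therefore
\[
V^!_m=\prod_{e=1,2}(-\hbar^{-1/2})^{d_e}\frac{(t)_{d_e}}{(q)_{d_e}},
\]
in agreement with Theorem \ref{thm: character}. Localizing on $\mathbb P^1$, Theorem \ref{thm: main} reads
\begin{multline*}
a_1^\zeta\,\frac{\Phi(ta_2/a_1)}{\Phi(a_2/a_1)}\;{}_2\phi_1\Bigl(\hbar^{-1},\hbar^{-1}\frac{a_1}{a_2};q\frac{a_1}{a_2};t^2q^\zeta\Bigr)+(a_1\leftrightarrow a_2)\\
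=\frac{\Phi(q)}{\Phi(t)}\sum_{d_1+d_2=\zeta}\frac{(t)_{d_1}(t)_{d_2}}{(q)_{d_1}(q)_{d_2}}\,a_1^{d_1}a_2^{d_2}.
\end{multline*}
This expresses a continuous $q$-ultraspherical polynomial as a sum of two basic hypergeometric series.

\subsection{A singular example}

Take a vertex of dimension two, with arrows to four vertices of dimension one, one of which is $\infty$. For generic stability, $X$ is the minimal resolution of the $D_4$ singularity. The flavor torus acts trivially on it. The Coulomb branch of $(G,N)$ is the closure of the minimal nilpotent orbit of $\mathfrak{so}_8$ \cite{BFN2}.

The smallest symmetric case of \eqref{eq: mirsym} is the nongeneric value $\zeta=(2;-1,-1,-1)$. The only balanced degree is $d=(1,1,1,1)$. Each particle has one leg of the central color, and this leg determines its flavor leg. So $\fS$ is trivial and $D_m\cong\mathsf X_4$. Up to a smooth factor, the space of discs is thus the germ of the isospectral Hilbert scheme at its singular point over the ideal $(x^2,y^2)$.

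By Theorem \ref{thm: character} and the Pieri rule,
\[
\hbar^2\,V^!_m=[P_{(2,2)}]\,p_1^4=\psi_1(\psi_1+\psi_2),\qquad
\psi_k=\frac{(1-q^k)(1-q^{k-1}t^2)}{(1-q^kt)(1-q^{k-1}t)} .
\]
At $\hbar=1$ this equals $2$, the dimension of the space of $SL_2$-invariants in $(\C^2)^{\otimes4}$.

\end{document}
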